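\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{Question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Attractor trees, Hitchin systems, and wall-crossing structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on the base of a meromorphic $GL_N$ Hitchin system with regular, non-resonant polar parts, the number of attractor trees with a given root is finite away from codimension two, and that their weighted count satisfies the support property and the wall-crossing formula. This constructs the canonical wall-crossing structure predicted by Kontsevich and Soibelman for these systems, in every rank and genus.
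\end{abstract}

\section{Introduction and background}

Invariants of Donaldson--Thomas type are often expressed as sums over \emph{attractor trees}, whose edges are gradient lines of a mass function. Such sums occur for
\begin{itemize}
\item quivers with potential, where the trees lie in a vector space \cite{AB};
\item Calabi--Yau threefolds, where they are the split attractor flows of supergravity \cite{DM};
\item complex integrable systems, where Kontsevich and Soibelman \cite{KS08,KS} propose to take the sum as the definition of the invariants.
\end{itemize}
In the third case the trees end on a discriminant, whose singularities can be very complicated. A priori there could be infinitely many trees with the same root, branching more and more often near these singularities. We address this for Hitchin systems.

\begin{Question}
Is the sum over attractor trees finite, and does it satisfy the wall-crossing formula?
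\end{Question}

\subsection{The Hitchin base}

Let $\mathcal C$ be a compact Riemann surface, $D$ an effective divisor, possibly non-reduced, and $L=K_{\mathcal C}(D)$. We assume throughout that
\begin{equation}\label{standing}
N\geq 2,\qquad \deg L>0,\qquad N\deg D\geq 4.
\end{equation}
Let $X$ be the total space of $L$, let $E\subset X$ be the pullback of $D$, and let $\lambda$ be the tautological 1-form, which has poles along $E$. A point $b=(\phi_1,\dots,\phi_N)$ of $\hat B=\bigoplus_{i=1}^N H^0(L^i)$ defines the spectral curve
\[
\Sigma_b=\{f_b=0\}\subset X,\qquad f_b=w^N+\phi_1w^{N-1}+\dots+\phi_N .
\]
Its \emph{polar part} is $q(b)=(\phi_i|_D)_i$. We call the polar part \emph{admissible} if $\Sigma_b$ has $N$ distinct points over each point of $D$, and the following holds for $0<N'<N$: whenever we select $N'$ of these points over each point of $D$, the residues of $\lambda$ at the selected points have nonzero sum.

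Let $B\subset\hat B$ be the dense open set with admissible polar part, and $d=\dim_\R B$. It is a union of fibres of $q$, and is preserved by the $\C^*$-action which scales $w$. For $b\in B$ the curve $\Sigma_b$ is reduced and smooth along $E$, and it is irreducible by the residue theorem. We write $B^0$ for the locus of smooth curves, $\Delta=B\setminus B^0$, and $\Delta^1\subset\Delta$ for the locus where the only singularity is one node.

The charge lattice and the central charge are
\[
\Gamma_b=H_1(\Sigma_b\setminus E,\Z),\qquad Z_b(\gamma)=\int_\gamma\lambda,\qquad y_b=\im Z_b .
\]
By $\ker y_b$ we mean the kernel in $\Gamma_b$. The loops around the punctures generate a sublattice $\Gamma_0$, on which $Z$ is determined by $q$. Over $B^0$ the lattices form a local system $\Gamma$, and $\Gamma_0$ is the kernel of the intersection form $\langle\cdot,\cdot\rangle$.

The variation of $\lambda$ identifies $T_bB$ with $H^0(\Sigma_b,\omega_{\Sigma_b}(E))$, and $\ker dq$ with $H^0(\omega_{\Sigma_b})$. Then $dZ$ is given by periods. Hence $(q,y)$ are local coordinates on $B^0$, subject only to the prescribed values of $y$ on $\Gamma_0$, and the map $(y,\re Z|_{\Gamma_0})$ is a submersion.

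Every $p\in B$ has a neighbourhood $U_p$ over which collapsing the Milnor fibres gives \emph{specialisation maps} $\spe_p:\Gamma_b\to\Gamma_p$, compatible under composition. For $p\in\Delta^1$ and $b\in B^0$ the kernel is generated by the vanishing cycle $e$.

\subsection{Attractor trees as gradient cycles}

A \emph{state} is a point of the $(d-1)$-dimensional manifold
\[
\W=\{(b,\gamma): b\in B^0,\ \gamma\in\Gamma_b\setminus\Gamma_0,\ Z_b(\gamma)\in\R_{>0}\}.
\]
We call $\gamma$ its \emph{charge} and $Z_b(\gamma)$ its \emph{mass}. Put $\gamma^\sharp=\langle\cdot,\gamma\rangle$. Let $\omega_\gamma$ be the holomorphic 1-form on $\Sigma_b$ whose imaginary part has periods $\gamma^\sharp$, and let $\norm\gamma$ be the $L^2$-norm of $\im\omega_\gamma$. The \emph{attractor flow} on $\W$ is $\dot b=\omega_\gamma$. It satisfies
\begin{equation}\label{flow}
\dot q=0,\qquad \dot y=\gamma^\sharp,\qquad \frac{d}{dt}Z(\gamma)=-\norm\gamma^2 .
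\end{equation}
Its lines are straight in the coordinates $y$. They are also the downward gradient lines of the mass, for the special K\"ahler metric on the fibres of $q$.

\begin{Def}\label{def:tree}
An \emph{attractor tree} is a finite tree with a univalent root, whose edges are directed away from the root and are mapped to nonconstant arcs of the attractor flow, subject to two conditions.
\begin{enumerate}
\item At an internal vertex the arcs meet over one point of $B^0$. The incoming charge is the sum of the outgoing charges, and these span a rank two lattice on which $\langle\cdot,\cdot\rangle\neq0$.
\item Each terminal edge, or \emph{leaf}, converges to a point of $\Delta^1$, and its charge is a multiple $ke$ of the vanishing cycle.
\end{enumerate}
The mass of the tree is the mass of its root. Trees are counted up to isomorphism.
\end{Def}

By (\ref{flow}), a tree with root $(b,\gamma)$ satisfies the \emph{calibration identity}
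\begin{equation}\label{calibration}
Z_b(\gamma)=\sum_{\text{edges}}\int\norm{\gamma_{\text{edge}}}^2\,dt .
\end{equation}
Away from the root and the discriminant, it is a lattice-weighted gradient cycle of the kind studied by Li \cite{Li}, calibrated by $-\re dZ$. Li obtains such cycles as adiabatic limits of special Lagrangians and associatives. He bounds the weights by the mass, using Stokes' formula for the calibration. He then combines the discreteness of the weights with Kirchhoff's law to control the branching near a point. We take these two steps as our starting point. The fibrations in \cite{Li} are smooth, and our main task is to carry out both steps across the discriminant, where $\norm\cdot$ degenerates.

\subsection{Kontsevich--Soibelman picture}

Consider the $\Q$-algebra with basis $X_\gamma$, $\gamma\in\Gamma$, and with product and Lie bracket
\[
X_\gamma X_\mu=(-1)^{\langle\gamma,\mu\rangle}X_{\gamma+\mu},\qquad [X_\gamma,X_\mu]=\langle\gamma,\mu\rangle X_\gamma X_\mu .
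\]
Take an open half-plane in a rank two lattice with $\langle\cdot,\cdot\rangle\neq 0$, and order its rays by $\gamma<\mu$ iff $\langle\gamma,\mu\rangle>0$. The \emph{wall-crossing formula} is the identity
\begin{equation}\label{WCF}
\prod_{\text{increasing rays}}\exp\Big(\sum_{\mu\in\text{ray}}a^-_\mu X_\mu\Big)=\prod_{\text{decreasing rays}}\exp\Big(\sum_{\mu\in\text{ray}}a^+_\mu X_\mu\Big)
\end{equation}
in the pronilpotent group of the Lie algebra. Solving it gives
\begin{equation}\label{WCFsolved}
a^-_\gamma=a^+_\gamma+\sum_{r\geq2}\frac1{r!}\sum_{\gamma_1+\dots+\gamma_r=\gamma}J(\gamma_1,\dots,\gamma_r)\,a^+_{\gamma_1}\cdots a^+_{\gamma_r},
\end{equation}
with symmetric rational coefficients $J$, which vanish when all the $\gamma_i$ are proportional. The \emph{weight} of a tree is the product of $J$ over its vertices and of $1/k^2$ over its leaves, divided by the order of its automorphism group. We write $A(b,\gamma)$ for the sum of the weights of the trees rooted at $(b,\gamma)$, provided there are finitely many.

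\begin{Def}\label{def:WCS}
A \emph{wall-crossing structure} is a $\Q$-valued function $a$ on the states for which $\ker y_b$ has rank one, with the following properties locally on $B^0$.
\begin{enumerate}
\item (Support property) If $a(b,\gamma)\neq0$ then $|\gamma|\leq CZ_b(\gamma)$, for a fixed norm on $\Gamma$.
\item For each $\gamma$, the function $a(\cdot,\gamma)$ is constant on the chambers cut out by finitely many hypersurfaces $\{y(\eta)=0\}$ with $\langle\eta,\gamma\rangle\neq0$.
\item If $\ker y_b$ has rank two and $\langle\cdot,\cdot\rangle\neq0$ on it, then (\ref{WCF}) holds in the half-plane $Z_b>0$. Here $a^-_\mu$ and $a^+_\mu$ are the values just before and just after $(b,\mu)$ on its flow line.
\end{enumerate}
\end{Def}

This spells out the notion of \cite[\S 2.1--2.2]{KS} in our setting. Pulling back by $(b,\theta)\mapsto e^{-i\theta}b$ gives a continuous family of stability data over $B^0$ with central charge $Z$ \cite[\S 2.3]{KS}.

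Kontsevich and Soibelman expect the tree count to define a canonical wall-crossing structure for all algebraic integrable systems with central charge \cite[\S 4.6, Conj. 4.6.7]{KS}. The meromorphic $GL_N$ Hitchin systems are their main example \cite[\S 8]{KS}. Their construction relies on unproved assumptions which guarantee finiteness.

\begin{rmk}
(Earlier work) Wang \cite{Wang} applies the construction to the pure $SU(2)$ and $SU(3)$ Seiberg--Witten systems, taking finiteness as a hypothesis. The finiteness results with a discriminant that we know of concern flows in one complex dimension. These include elliptic K3 surfaces \cite{Lin} and local $\mathbb P^2$ \cite{BDLP}; see also \cite{LPR} for local $\mathbb P^1\times\mathbb P^1$. Denef and Moore \cite[App. C]{DM} obtain a partial result for compact threefolds at large volume. For $N=2$ there is a categorical construction of invariants from quadratic differentials \cite{BS}, and in higher rank there is a physical construction by spectral networks \cite{GMN}.
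\end{rmk}

\subsection{Main results}

\begin{thm}\label{thm:finite}
There is a closed subset of $\W$ of Hausdorff codimension at least two, outside which the number of attractor trees with a given root is locally bounded. For $b$ outside a subset of $B^0$ of codimension at least two, and for every $M$, only finitely many trees of mass at most $M$ are rooted over the circle $\{e^{-i\theta}b\}$.
\end{thm}

To state uniqueness, we ask that only vanishing cycles can become massless.

\begin{Def}
A set of states is \emph{gapped} if for every $p\in B$ there is $c>0$ such that $\spe_p\gamma=0$ for all its members $(b,\gamma)$ with $b$ near $p$ and $Z_b(\gamma)<c$.
\end{Def}

\begin{thm}\label{thm:WCS}
There is a unique wall-crossing structure $a$ on $B^0$ whose support is gapped, and such that for each $k\neq 0$ we have $a(b,ke)=1/k^2$ near $\Delta^1$. It agrees with the tree count $A$ almost everywhere on $\W$.
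\end{thm}

\begin{rmk}
Theorem \ref{thm:WCS} gives stability data for every smooth spectral curve with admissible polar part. We do not prove the auxiliary assumptions of \cite{KS}, and our uniqueness statement uses the gap condition in place of their support cone. We do not treat non-admissible polar parts, or the cases excluded by (\ref{standing}), such as $D=0$.
\end{rmk}

\textbf{Organization}. Section \ref{sect:mass} bounds the charge of a tree by its mass, uniformly up to the discriminant. Section \ref{sect:discriminant} describes the periods near singular curves. In section \ref{sect:chains} we show that a broken flow line can break infinitely often, or converge to $\Delta\setminus\Delta^1$, only in codimension two. In section \ref{sect:WCS} we show that any failure of finiteness or of local constancy propagates along a broken flow line. We deduce the theorems, and close with some questions.

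\section{Mass estimates}\label{sect:mass}

Fix a Hermitian metric on $L$, and put $R(b)=\max_i(1,\norm{\phi_i}_{C^0}^{1/i})$.

\begin{lem}\label{lem:speed}
Along a flow line of charge $\gamma$,
\[
\norm{\dot\phi_i}_{C^0}\leq CR^{i-1}\min(\norm\gamma,\norm\gamma^2),
\]
with $C$ independent of the state. Consequently, a path of flow arcs which starts in a given compact subset of $B$ and has $\int\norm\gamma^2dt\leq M$ stays in a fixed compact subset of $B$, and its length is $O(\int\norm\gamma^2dt)$.
\end{lem}

\begin{proof}
The map $\Sigma_b\to\mathcal C$ has at most $N(N-1)\deg L$ branch points. Fix a larger number of disjoint closed coordinate discs in $\mathcal C\setminus D$. Over at least one of them, $\Sigma_b$ splits into sheets $\lambda=w_j(z)dz$, and $\omega_\gamma=\dot w_jdz$ on the $j$-th sheet. The mean value inequality gives $|\dot w_j|\leq C\norm\gamma$ on the concentric disc of half the radius.

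Since $\im\omega_\gamma$ has integral periods, it is the differential of a map $\Sigma_b\to\R/\Z$. The integral of $|\re\omega_\gamma|$ is the same over all regular level sets, and by the coarea formula it equals $\norm\gamma^2$. Take $z$ in the smaller disc, and a primitive of $\omega_\gamma$ on the $j$-th sheet. By Bloch's theorem, the primitive maps some subdomain biholomorphically onto a disc of radius $C^{-1}|\dot w_j(z)|$. The horizontal chords of this disc come from arcs of level sets. Hence $|\dot w_j(z)|\leq C\norm\gamma^2$.

Up to sign, the $\phi_i$ are the elementary symmetric functions of the $w_j$, and $|w_j|\leq CR$. This proves the estimate on the smaller disc. The supremum over that disc is a norm on the finite dimensional space $H^0(L^i)$, so the estimate holds globally. It implies $|\dot R|\leq C\norm\gamma^2$. As $q$ is constant, the last assertion follows.
\end{proof}

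Let $\mathcal R\subset\W$ be the closure of the set of roots of attractor trees. Every state on an edge of a tree lies in $\mathcal R$.

\begin{prop}\label{prop:charge}
(Charge bound) Given $p\in B$ and $M>0$, there is a constant $C$ such that
\[
|\spe_p\gamma|\leq CZ_b(\gamma)
\]
for all $(b,\gamma)\in\mathcal R$ with $b$ near $p$ and $Z_b(\gamma)\leq M$. In the quotient $\Gamma_p/\Gamma_0$, the inequality holds with no restriction on the mass. In particular $\mathcal R$ is gapped.
\end{prop}

\begin{proof}
We first observe that if $\sigma:\Gamma_{p'}\to\R$ is linear and vanishes on $\Gamma_0$, then
\begin{equation}\label{hodge}
|\sigma(\spe_{p'}\gamma)|\leq C\norm\gamma\qquad\text{near }p'.
\end{equation}
Indeed $\sigma\in H^1(\Sigma_{p'},\R)$ is represented by a smooth closed 1-form on a neighbourhood of $\Sigma_{p'}$ in $X$. The nearby curves have bounded area, so its restrictions to them are bounded in $L^2$, and (\ref{hodge}) is the Cauchy--Schwarz inequality.

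It suffices to prove the proposition for roots of trees. By Lemma \ref{lem:speed} these trees lie in a fixed compact set, over a small neighbourhood of $q(p)$ on which $\Gamma_0$ is constant. Cover this set by finitely many $U_{p_j}$, with $p_0=p$, and take a subordinate partition of unity $\chi_j$ with $\chi_0=1$ near $p$.

Let $\sigma_0:\Gamma_p\to\R$ be linear. As $\Sigma_{p_j}$ is irreducible, the only relation among the loops around its punctures is that their sum is zero. So we can choose $\sigma_j:\Gamma_{p_j}\to\R$ agreeing with $\sigma_0$ on $\Gamma_0$. Define
\[
\sigma(b,\gamma)=\sum_j\chi_j(b)\,\sigma_j(\spe_{p_j}\gamma).
\]
This quantity is additive at the vertices of a tree, and vanishes near the ends of the leaves. On the support of $\chi_i$, its derivative along an edge is
\[
\sum_j\dot\chi_j\,(\sigma_j\circ\spe_{p_j}-\sigma_i\circ\spe_{p_i})(\gamma).
\]
Near any $p'\in U_{p_i}\cap U_{p_j}$, the functional in brackets factors through $\spe_{p'}$ and vanishes on $\Gamma_0$, so (\ref{hodge}) applies to it. Also $|\dot\chi_j|\leq C\norm\gamma$ by Lemma \ref{lem:speed}. By compactness, the derivative is bounded by $C\norm\gamma^2$. Integrating over the tree and using (\ref{calibration}), we obtain $|\sigma_0(\spe_p\gamma)|\leq CZ_b(\gamma)$ at the root.

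If $\sigma_0$ vanishes on $\Gamma_0$, we can use $\sigma=\chi_0\,\sigma_0\circ\spe_p$, and then the constant does not involve $M$.
\end{proof}

Taking $p\in B^0$, we see that near $p$ the masses in $\mathcal R$ are bounded below, and only finitely many charges have mass at most $M$.

\section{Local structure near the discriminant}\label{sect:discriminant}

Let $p\in\Delta$. On $U_p\cap B^0$ put $V=\ker\spe_p$, and let $I\subset\Gamma$ be its orthogonal complement. The rank of $V$ is the total Milnor number of $\Sigma_p$, and $V\cap\Gamma_0=0$ by irreducibility. Classes in $I$ are represented by cycles avoiding the Milnor fibres. They are therefore monodromy invariant, and their periods are holomorphic on all of $U_p$. We obtain a real analytic map
\[
\Psi=(q,y|_I):U_p\to\mathcal N,\qquad \dim\mathcal N=d-\operatorname{rk}V,
\]
where $\mathcal N$ is the manifold of pairs with the prescribed values on $\Gamma_0$. It is a submersion on $U_p\cap B^0$, and also on the hypersurface $\{y(\gamma)=0\}$ when $\gamma\notin I$. A flow line is mapped to a straight line with velocity $\gamma^\sharp|_I$, and this velocity depends only on $\spe_p\gamma$.

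\subsection{Nodal curves}\label{sect:nodal}

Suppose $\Sigma_p$ has only nodes, with vanishing cycles $e_1,\dots,e_r$, and put $\zeta_j=Z(e_j)$. Up to a constant, $d\zeta_j$ is the residue at the $j$-th node. These residues can be prescribed freely, since $H^1(K(E))=0$ on the normalisation. Thus the $\zeta_j$ are part of a coordinate system, and $\Delta=\{\zeta_1\cdots\zeta_r=0\}$. By the Picard--Lefschetz formula, the anticlockwise monodromy around $\zeta_j=0$ is $\mu\mapsto\mu+\langle e_j,\mu\rangle e_j$, and
\begin{equation}\label{periods}
Z(\mu)=\sum_j\frac{\langle e_j,\mu\rangle}{2\pi i}\,\zeta_j\log\zeta_j+\text{holomorphic}.
\end{equation}
The same description holds in $\hat B$ near a reducible nodal curve unramified over $D$.

On each closed \emph{quadrant} $\{\pm\im\zeta_1\geq0,\dots,\pm\im\zeta_r\geq0\}$ we can trivialise $\Gamma$. There $Z$ extends continuously, with value $Z_{p'}\circ\spe_{p'}$ at $p'\in\Delta$.

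Now let $r=1$. The quadrants are two halves $H^\pm$, which meet along the \emph{wall} $\{y(e)=0\}$. The functions $(\Psi,\re\zeta)$ are real analytic coordinates near $p$, since a holomorphic form on the normalisation with real periods is zero. On either half choose $e'$ with $\langle e,e'\rangle=1$. By (\ref{periods}),
\[
\frac{\partial y(e')}{\partial\re\zeta}=\frac1{2\pi}\log\frac1{|\zeta|}+O(1)>0 .
\]
So $(q,y)$ maps each half homeomorphically onto a neighbourhood in a closed half-space. In these coordinates $\Delta$ is a real analytic hypersurface of the wall, with equation
\[
u:=y(e')-\psi(\Psi)=0
\]
for a real analytic function $\psi$. On the wall, $u$ has the sign of $\zeta$. Along a flow line of charge $\mu$,
\begin{equation}\label{udot}
\dot u=k(\mu)+O(|\spe_p\mu|),\qquad\text{where } k(\mu)=\langle e',\mu\rangle,\quad k(e)=-1 .
\end{equation}

We call $p\in\Delta^1$ \emph{exceptional} if there are linearly independent $\mu,\eta\in\Gamma_p$ with $Z_p(\mu)\in\R_{>0}$ and $Z_p(\eta)\in\R$.

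\begin{lem}\label{lem:exceptional}
No nonzero $\xi\in\Gamma_p\otimes\R$ has $Z(\xi)\equiv0$ near $p$ on $\Delta^1$. The exceptional points form a set of Hausdorff dimension at most $d-4$.
\end{lem}

\begin{proof}
By (\ref{standing}), $L^{N-1}$ is base point free and $L^N$ is very ample. So for each $x\in X\setminus E$, the equations $f_b(x)=df_b(x)=0$ are three independent affine conditions on $b\in\hat B$. The pairs $(b,x)$ satisfying them form an affine bundle over $X\setminus E$. Hence the locus of curves with a singular point off $E$ is irreducible. If $\Delta^1$ is nonempty, it is connected and dense in this locus.

Choose $\varphi\in H^0(L^{N-1})$ with simple zeros away from $D$. The curve $w(w^{N-1}-\varphi)=0$ is unramified over $D$, and has two smooth components meeting in nodes. Its vanishing cycles, suitably oriented, satisfy $e_1+\dots+e_r\in\Gamma_0$.

Suppose $Z(\xi)\equiv0$. Continue this identity along $\Delta^1$ to the hypersurface $\{\zeta_1=0\}$ near the reducible curve. The monodromy around $\zeta_j=0$ gives $\langle e_j,\xi\rangle\zeta_j\equiv0$, so $\langle e_j,\xi\rangle=0$ for $j\geq2$. It follows that $\langle e_1,\xi\rangle=0$, so $\xi$ comes from the punctured normalisation $\tilde\Sigma\setminus E$ of the one-nodal curve. Differentiating along $\Delta^1$, we find that every section of $K_{\tilde\Sigma}(E)$ has zero period on $\xi$. The real parts of these sections span $H^1(\tilde\Sigma\setminus E,\R)$. Thus $\xi=0$.

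For independent $\mu,\eta$, the ratio $Z(\eta)/Z(\mu)$ is therefore not a real constant on $\Delta^1$. It is real only on a proper real analytic subset, which is locally $\C^*$-invariant. The condition $Z(\mu)>0$ lowers the dimension by one more.
\end{proof}

\subsection{Equisingular strata}

Partition $\Delta$ into finitely many smooth, connected, $\C^*$-invariant locally closed subvarieties $S$, over which the curves are equisingular and can be normalised simultaneously. Define
\[
\kappa(S)=\dim\mathcal N-\dim_\R S=2\operatorname{codim}_\C S-\operatorname{rk}V .
\]
The next lemma uses the classical tangent space bounds for Severi varieties \cite{AC,DH}.

\begin{lem}\label{lem:strata}
Every stratum satisfies one of the following:
\begin{enumerate}
\item $\kappa\geq3$;
\item all the singularities are nodes;
\item $\kappa=2$, and there is a single singular point, of type $A_{2l}$.
\end{enumerate}
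\end{lem}

\begin{proof}
Let $p\in S$, and let $\nu:\tilde\Sigma\to X$ be the normalisation of $\Sigma_p$. Let $\delta$ be the total delta invariant, and $\tau=\sum_x(r_x-1)$, where $r_x$ is the number of branches at $x$. Milnor's formula \cite[Thm. 10.5]{Milnor} gives $\operatorname{rk}V=2\delta-\tau$.

A vector in $T_pS$ gives a first order deformation $\dot\nu$, and the corresponding 1-form is $d\lambda(\dot\nu,d\nu(\cdot))$. It is holomorphic away from $E$, and vanishes on the ramification divisor of $\nu$. Thus $T_pS\subset H^0(K_{\tilde\Sigma}(E))$, say with codimension $c_S$. The latter space has codimension $\delta$ in $T_pB$, so
\[
\kappa=2c_S+\tau .
\]
Since $E$ has degree $N\deg D\geq4$ on $\tilde\Sigma$, every subscheme of length at most three imposes independent conditions on $H^0(K_{\tilde\Sigma}(E))$.

Suppose $c_S=0$. Then $\nu$ is an immersion. At the preimages of a singular point $x$, the values of our 1-form are linear functions of the velocity $\dot x\in\C^2$. Three branches, or two tangent branches, would impose a linear relation on these values and force $c_S\geq1$. So all singularities are nodes.

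The only remaining case with $\kappa\leq2$ is $c_S=1$, $\tau=0$. Then all singularities are unibranch, and the ramification divisor has degree one. So there is just one singular point, and it has multiplicity two.
\end{proof}

\subsection{Cusps}

Suppose $\Sigma_p$ has a single singular point, of type $A_{2l}$. The Milnor fibre has connected boundary, so $\Gamma=I\oplus V$. We write $\gamma=\gamma_I+\gamma_V$.

Choose Darboux coordinates $(z,w)$ at the singular point, with $\{z=0\}$ not tangent to $\Sigma_p$. By Weierstrass preparation, the nearby curves have the form
\[
\tilde w^2=Q_b(z),\qquad \tilde w=w-w_b(z),
\]
over a fixed disc. Here $Q_b$ has $n=2l+1$ zeros $z_j$, which tend to the origin as $b\to p$. On $V$, the periods of $\lambda$ are those of $\tilde w\,dz$. Let $z_0$ be the mean of the zeros, and put
\[
\rho(b)=\max_{2\leq m\leq n}\Big|\sum_j(z_j-z_0)^m\Big|^{1/m}.
\]
This is comparable to $\max_j|z_j-z_0|$. It is continuous, it vanishes at $p$, and it is positive on $B^0\cup\Delta^1$. The following estimate plays the role of the bound on the primitive of the calibration in the monotonicity formula of \cite{Li}.

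\begin{lem}\label{lem:primitive}
Along every flow line near $p$, for almost every $t$,
\[
|Z(\gamma_V)|\,\Big|\frac{d}{dt}\log\rho\Big|\leq C\norm\gamma^2 .
\]
\end{lem}

\begin{proof}
For a large fixed $C_0$, we have $|Q_b|\asymp\rho^n$ on the annulus $C_0\rho\leq|z-z_0|\leq2C_0\rho$. Since $n$ is odd, the preimage of the annulus is connected and its core curve bounds. So $\tilde w\,dz$ has a primitive $G$ there, with $|G|\leq C\rho^{n/2+1}$.

Let $\chi$ be a cutoff function, equal to $1$ near the inner circle and to $0$ near the outer circle, with $|d\chi|\leq C/\rho$. Define a closed 1-form $\beta$ on $\Sigma_b$ to be $\tilde w\,dz$ over the inner disc, $d(\chi G)$ over the annulus, and zero elsewhere. Then $\int_\gamma\beta=Z(\gamma_V)$ and $\norm\beta_{L^2}\leq C\rho^{n/2+1}$. Hence
\begin{equation}\label{primitive}
|Z(\gamma_V)|\leq C\rho^{n/2+1}\norm\gamma .
\end{equation}

The part of $\omega_\gamma$ which is odd under $\tilde w\mapsto-\tilde w$ is $\dot Q\,dz/2\tilde w$. Its $L^2$-norm over the annulus is at most $C\norm\gamma$. So $|\dot Q/Q|\leq C\rho^{-n/2-1}\norm\gamma$ on the middle circle. For a constant $z_*$, integration over this circle gives
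\[
\frac d{dt}\sum_j(z_j-z_*)^m=-\frac m{2\pi i}\oint(z-z_*)^{m-1}\frac{\dot Q}Q\,dz .
\]
Take $z_*$ to be the current value of $z_0$. The right side is then $O(\rho^{m-n/2-1}\norm\gamma)$, and the case $m=1$ bounds $\dot z_0$. We conclude that $|\dot\rho|/\rho\leq C\rho^{-n/2-1}\norm\gamma$. Multiplying by (\ref{primitive}) proves the lemma.
\end{proof}

\begin{lem}\label{lem:height}
If a flow line with charge $\gamma\in I$ converges to $p$, then $y(v)=0$ along it for some nonzero $v\in V$.
\end{lem}

\begin{proof}
Let $h(b)$ be the infimum of the height $\int|\im(\sqrt{Q_b}\,dz)|$ over paths in the disc which join two distinct zeros. In the flat metric of $Q_b\,dz^2$, the zeros are much closer to each other than to the boundary, so any two are joined by a shortest geodesic.

For a holomorphic quadratic differential on a disc, a geodesic arc is simple and minimises the height among arcs with the same endpoints, because it crosses each regular horizontal trajectory at most once \cite[\S 14, \S 24]{Strebel}. Our geodesics consist of saddle connections. Thus $h(b)$ is the height of a saddle connection between distinct zeros. Its double lift is a nonseparating curve, so $2h(b)=|y_b(v)|$ for some nonzero $v\in V$.

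The function $h$ is continuous on $B^0$, since the flat structures vary continuously and the geodesics have bounded length. It tends to zero as $b\to p$. Since $\langle V,\gamma\rangle=0$, the countable set $y_b(V)$ is constant along our flow line. So $h$ is constant along the line, and hence zero.
\end{proof}

\section{Broken flow lines}\label{sect:chains}

We call a family of flow lines \emph{thin} if its union has Hausdorff dimension at most $d-3$, that is, codimension at least two in $\W$. Taking the product with an interval raises Hausdorff dimension by exactly one. Using countably many flow boxes, we obtain two equivalent conditions: each line has a subarc in a fixed set of dimension at most $d-3$; or the family meets every transversal in dimension at most $d-4$.

\begin{Def}
Let $\mathcal G\subset\W$ be gapped. A \emph{chain} in $\mathcal G$ is a finite or infinite sequence of open flow arcs in $\mathcal G$, each starting over the point $p'\in B$ where the previous one ends. At such a junction, the incoming charge $\gamma$ and the outgoing charge $\gamma'$ are related in one of two ways.
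\begin{itemize}
\item[(R)] We have $p'\in B^0$, and $\gamma-\gamma'$ is a sum of \emph{side charges} $\mu$ with $(p',\mu)\in\mathcal G$, not all orthogonal to $\gamma$. Moreover $\gamma'$ is not orthogonal to $\ker y_{p'}$.
\item[(N)] We have $p'\in\Delta^1$. Either $\langle e,\gamma\rangle=0$ and $\gamma'=\gamma$, or $\langle e,\gamma\rangle\neq0$ and $\spe_{p'}\gamma'=s\spe_{p'}\gamma$ with $0<s\leq1$.
\end{itemize}
\end{Def}

The mass is nonincreasing along a chain. By Lemma \ref{lem:speed}, every chain converges to a point of $B$.

\begin{prop}\label{prop:chains}
Consider the chains which are infinite, or converge to a point of $\Delta\setminus\Delta^1$, or converge to an exceptional point of $\Delta^1$. The flow lines containing their first arcs form a thin family.
\end{prop}

\begin{proof}
\emph{Step 1: thinness passes backwards through a junction.} Suppose the outgoing lines belong to a thin family. At a junction of type (R), the outgoing line meets one of countably many transversals $\{y(\eta)=0\}$. At a junction of type (N) with $\langle e,\gamma\rangle\neq0$, it meets the wall transversally, in the coordinates $(q,y)$ on $H^\pm$. In both cases the coordinates of the junction points form a set of dimension at most $d-4$. The incoming lines are straight lines through these points in countably many directions, so they form a thin family. At a junction of type (N) with $\langle e,\gamma\rangle=0$, the two arcs lie on the same straight line in the wall, and the conclusion is immediate.

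It therefore suffices to find countably many thin families such that each of our chains has an arc in one of them.

\emph{Step 2: the specialised charge stabilises.} Let $p$ be the limit of the chain, and $m_*\geq0$ the limit of the mass. The masses of the side charges have a finite sum. As $\mathcal G$ is gapped, after discarding an initial part of the chain all side charges lie in $V=\ker\spe_p$. If $p\in B^0$, then $V=0$ and the chain is finite. So we may assume $p\in\Delta$.

By charge conservation, junctions of type (R) now preserve $\spe_p\gamma$. Junctions of type (N) multiply it by some $s\in(0,1]$, and this can change a lattice vector only finitely often. Discarding a further initial part, we obtain a \emph{tail} on which $\bar\gamma=\spe_p\gamma$ is constant. It has the following properties.
\begin{enumerate}
\item[(a)] The image of the tail under $\Psi$ moves with constant velocity $\gamma^\sharp|_I$, and converges to $\Psi(p)$.
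\item[(b)] If $\bar\gamma\neq0$, then $m_*>0$ by the gap condition.
\item[(c)] If $\gamma\in I$ on some arc of the tail, then no later junction has type (R), and the charge never changes again. In this case $Z_p(\gamma)=m_*$.
\end{enumerate}
For (c), note that the side charges, and the vanishing cycles at the junctions, all lie in $V$.

Let $S$ be the stratum of $p$. We cover it by countably many open sets on which $V$, $I$ and $\Psi$ are fixed. In each of them there are countably many choices for the charges which appear below.

\emph{Step 3: nodal strata.} Here $V\subset I$. For $v\in V$, property (a) says that $y(v)$ is an affine function of time along the tail, with slope $\langle v,\gamma\rangle$ and limit zero. It can vanish before the end only if its slope is zero. This excludes junctions of type (R), and those of type (N) with $\langle e,\gamma\rangle\neq0$. It also confines the tail to one quadrant. In the coordinates $(q,y)$ on that quadrant, the tail is a single straight segment ending at $(q,y)(p)$.

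If $p$ has at least two nodes, or is exceptional, then it ranges over a set of dimension at most $d-4$, by section \ref{sect:nodal}. The corresponding segments form a thin family. If $p\in\Delta^1$, the chain cannot be infinite. Otherwise the segment would lie in the wall and meet the analytic hypersurface $\{u=0\}$ in a sequence converging to $p$, so it would be contained in $\Delta$.

\emph{Step 4: strata with $\kappa\geq3$.} By (a), the image of the tail lies in the set
\[
Y=\Psi(S)+\R\,\gamma^\sharp|_I\subset\mathcal N,
\]
which has codimension at least $\kappa-1$. We can improve this to $\kappa$ in two situations. One is $\bar\gamma=0$, when the velocity vanishes. The other is when $Z_p(\eta)\in\R_{>0}$ for some $\eta\in I$. Then we replace $S$ by $S\cap\{Z(\eta)\in\R_{>0}\}$, which is a real hypersurface of $S$ by $\C^*$-invariance.

The preimage of $Y$ in $\W$ has codimension at least $\operatorname{codim}Y$ where $\gamma\notin I$, and at least $\operatorname{codim}Y-1$ where $\gamma\in I$. In the second case one of the two improvements applies, by (b) and (c). So in all cases an arc of the tail lies in a set of codimension at least $\kappa-1\geq2$.

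\emph{Step 5: cuspidal strata.} By Lemma \ref{lem:strata}, it remains to treat a single $A_{2l}$ point, with $\kappa=2$. If $\bar\gamma=0$, then $\gamma\in V$, so $\gamma\notin I$, and the count in Step 4 gives codimension two.

Suppose $\bar\gamma\neq0$. The component $\gamma_I$ is constant along the tail, and
\[
Z(\gamma_V)=Z(\gamma)-Z(\gamma_I)\longrightarrow m_*-Z_p(\gamma_I).
\]
The function $\rho$ is positive along the tail and tends to zero, so $\log\rho$ has infinite variation. Since $\int\norm\gamma^2dt$ is finite, Lemma \ref{lem:primitive} forces the above limit to vanish. Thus $Z_p(\gamma_I)=m_*>0$, and we may take $Y$ of codimension at least two. This settles the case $\gamma\notin I$.

If $\gamma\in I$, we claim that $y(v)=0$ along some arc, for a nonzero $v\in V$. If there is a later junction, it has type (N), and we take its vanishing cycle. Otherwise we apply Lemma \ref{lem:height}. Since $v\notin I$, the map $(\Psi,y(v))$ is a submersion. So the arc lies over a set of codimension at least three in $B^0$, as required.
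\end{proof}

\section{Finiteness and wall-crossing}\label{sect:WCS}

Let $\mathcal V\subset\W$ be the closure of the set of incoming states at vertices of attractor trees. By Prop. \ref{prop:charge}, near a given $b\in B^0$ a charge $\gamma$ splits at vertices in only finitely many ways. So $\mathcal V$ lies locally in a finite union of hypersurfaces $\{y(\eta)=0\}$ with $\langle\eta,\gamma\rangle\neq0$. These are transverse to the flow. Hence $\mathcal V$ meets each flow line in a discrete set, and divides it into open \emph{segments}.

\begin{Def}
A segment is \emph{tame} if on a neighbourhood in $\W$ of one of its points, the number of trees with a given root is bounded, and $A$ is almost everywhere equal to a constant. Otherwise it is \emph{wild}.
\end{Def}

Sliding the root along a segment gives a weight-preserving bijection of trees, so the choice of point is irrelevant. Wild segments lie in $\mathcal R$. We will show that a wild segment can be continued to a chain of wild segments.

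\subsection{Propagation through smooth fibres}

We need the existence of a scattering diagram with prescribed incoming data in a vector space. This is due to Kontsevich and Soibelman \cite[\S 3]{KS}; see also \cite[\S 1]{GHKK}. We include the argument in the form that we use.

Let $F\subset\Gamma\setminus\Gamma_0$ be a finite subset of an open half-space, and fix numbers $\alpha_\mu\in\Q$ for $\mu\in F$. A \emph{core} is a tree in $\operatorname{Hom}(\Gamma,\R)$, in which an edge of charge $\mu$ lies in $\{y(\mu)=0\}$ and has velocity $\mu^\sharp$. Its vertices are as in Def. \ref{def:tree}. Its leaves are half-lines with charges $\mu\in F$, and they carry the weights $\alpha_\mu$.

\begin{lem}\label{lem:core}
Fix $\gamma\in F$. For almost every $y$ with $y(\gamma)=0$, and for $t\gg|y|$, the weighted number of cores rooted at $(y-t\gamma^\sharp,\gamma)$ is independent of $y$ and $t$.
\end{lem}

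\begin{proof}
Grade the semigroup generated by $F$ by a linear form which is positive on $F$. Let $G$ be the corresponding nilpotent group, truncated above the degree of $\gamma$. For each $y$, an element $g\in G$ factors uniquely as $g_-g_0g_+$, according to the sign of $y$ on the charges. Let $a_g(y,\mu)$ be the coefficient of $X_\mu$ in $\log g_0$.

For $y$ near $y_0$, the middle factor at $y$ is found by factorising the middle factor at $y_0$. If $\ker y_0$ has rank two and $\langle\cdot,\cdot\rangle\neq0$ on it, the two sides of (\ref{WCF}) are two factorisations of this same element. So $a_g$ satisfies the wall-crossing formula.

Now take $y_0=\pm\mu^\sharp$, with $\mu\notin\Gamma_0$. The middle factor involves only charges orthogonal to $\mu$. No bracket of such charges produces $X_\mu$, so on their subgroup the coefficient of $X_\mu$ in the logarithm is a homomorphism. Hence $a_g(y\pm t\mu^\sharp,\mu)$ is a constant $a_g^\pm(\mu)$, for $y(\mu)=0$ and $t\gg|y|$.

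The constant $a_g^+(\mu)$ equals the coefficient of $X_\mu$ in $\log g$, plus a polynomial in the coefficients of lower degree. So we can choose $g$ inductively, with $a_g^+(\mu)=\alpha_\mu$ on $F$ and $a_g^+(\mu)=0$ otherwise. Iterating (\ref{WCFsolved}) along generic lines identifies the weighted number of cores with $a_g^-(\gamma)$.
\end{proof}

Let $(b,\gamma)$ be a state. A \emph{limit vertex} at $b$ is a splitting of a charge which occurs at vertices of trees arbitrarily close to $b$. Its summands define states of $\mathcal R$ over $b$. Let $F$ be the smallest set which contains $\gamma$, and which contains the summands of every limit vertex that splits one of its elements. It is finite by Prop. \ref{prop:charge}.

For $\mu\in F\setminus\{\gamma\}$, passing from $\gamma$ to $\mu$ is a junction of type (R) in $\mathcal R$. Indeed, take as side charges the summands discarded at the successive splittings. Those of the first splitting cannot all be orthogonal to $\gamma$, since the form is nondegenerate on the lattice of a vertex. For the same reason, $\mu$ is not orthogonal to $\ker y_b$.

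\begin{lem}\label{lem:regular}
Suppose the segments leaving $(b,\mu)$ are tame for all $\mu\in F$. Then the segment arriving at $(b,\gamma)$ is tame, and the number of trees is bounded near $(b,\gamma)$.
\end{lem}

\begin{proof}
Let $\alpha_\mu$ be the constant value of $A$ near the segment leaving $(b,\mu)$. We use the coordinates $(q,y-y_b)$, on a neighbourhood of $b$ so small that every vertex in it with incoming charge in $F$ has the splitting of a limit vertex. In this neighbourhood, fix a small transversal to each outgoing segment, and a state $s_0$ on the incoming segment.

The cores with root charge $\gamma$ have finitely many combinatorial types. For a given type, each vertex is the intersection of its incoming edge with a transverse hyperplane through the origin. So the type and the root determine the core. If the line of the root passes within $\epsilon$ of the origin, all vertices are within $C\epsilon$ of the origin. By the choice of neighbourhood, the same holds for the part of an attractor tree before its edges reach the transversals.

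Thus for roots near $s_0$, or near $(b,\gamma)$, cutting along the transversals gives a bijection. An attractor tree corresponds to a core, together with one attractor tree rooted on each leaf of the core, at the point where it meets its transversal. This bounds the number of trees.

For each type and each leaf, the map from the line of the root to the line of the leaf is a local diffeomorphism. So for almost every root, the trees on a leaf of charge $\mu$ have total weight $\alpha_\mu$. Near $s_0$, the function $A$ is therefore almost everywhere the weighted number of cores, which is constant by Lemma \ref{lem:core}.
\end{proof}

\subsection{Propagation through a node}

Let $p\in\Delta^1$, with the notation of section \ref{sect:nodal}. Prop. \ref{prop:charge} gives no control of the component of a charge along $e$. We first bound this component from one side.

\begin{lem}\label{lem:outward}
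Given $M$, there is $k_0$ with the following property. Suppose a tree of mass at most $M$ has root $(b,\mu)$, with $b\in H^\pm$ near $p$. Then $k(\mu)\leq k_0$ if $u(b)\geq0$, and $k(\mu)\geq-k_0$ if $u(b)\leq0$.
\end{lem}

\begin{proof}
The two cases are symmetric, so let $u(b)\geq0$. Continue $e'$ across the half-wall $\zeta>0$, and consider a small box
\[
|\Psi-\Psi(p)|\leq2\epsilon,\qquad 0\leq u\leq2\epsilon,
\]
on which Prop. \ref{prop:charge} holds. We take $b$ in the box of half this size. A state of $\mathcal R$ over the box with mass below the gap $c$ has charge $je$. As its mass $j\zeta$ is positive and $u\geq0$, we have $j>0$, so $k(je)<0$.

Suppose $k(\mu)>k_0$. Follow a branch of the tree, choosing at each vertex the outgoing charge with the largest ratio $k/Z$. Both $k$ and $Z$ are additive, and $Z$ is positive and decreases along edges. So the ratio stays above $k_0/M$. While the branch is in the box it has $k>0$, hence $Z\geq c$, hence $k\geq k_0c/M$. In particular it cannot end in the box.

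For large $k_0$, equation (\ref{udot}) gives $\dot u\geq k_0c/2M$, whereas $|\dot\Psi|\leq CM$. So the branch leaves the box through the face $u=2\epsilon$. This face is a compact subset of $B^0$, and Prop. \ref{prop:charge} bounds $k$ there independently of $k_0$. For large $k_0$ we have a contradiction.
\end{proof}

\begin{lem}\label{lem:node}
Suppose a flow arc in $\mathcal R$ of charge $\gamma$ converges to a non-exceptional point $p\in\Delta^1$. Then it has a last segment. If this segment is wild, then some wild segment leaves $p$ and forms with it a junction of type (N).
\end{lem}

\begin{proof}
First let $\gamma=je$. A tree rooted near $p$ with this charge has small mass, so it stays near $p$, and all its charges lie in $\Z e$. Thus it has no vertices. The flow line itself stays near $p$ and continues until $\zeta=0$. So there is exactly one tree, and
\begin{equation}\label{initial}
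A(b,je)=1/j^2\qquad\text{near }p .
\end{equation}
This holds at every $p\in\Delta^1$, and the last segment is tame.

Now let $\bar\gamma=\spe_p\gamma\neq0$. Then $Z_p(\bar\gamma)>0$, and $\ker y_p$ has rank one because $p$ is not exceptional.

\emph{Vertices near $p$.} Fix a charge $\mu$ on $H^+$ or $H^-$ whose specialisation is a positive multiple of $\bar\gamma$. Consider a vertex near $p$ which splits $\mu$, say with $u\geq0$. The summands in $\Z e$ have $k<0$. The other summands are bounded in number and have bounded specialisation by Prop. \ref{prop:charge}, and they have $k\leq k_0$ by Lemma \ref{lem:outward}. The values of $k$ add up to $k(\mu)$, so only finitely many splittings are possible.

After shrinking the neighbourhood, we need only consider splittings which occur arbitrarily near $p$. Their summands specialise into $\ker y_p$, hence to nonnegative multiples of $\bar\gamma$. So the vertex lattice spans $\Q\mu+\Q e$. Consequently such a vertex can exist only if $\langle e,\gamma\rangle\neq0$, and then it lies on the wall. In particular our arc has a last segment.

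\emph{The case $\langle e,\gamma\rangle=0$.} The arc lies on a straight line in the wall, which meets $\Delta$ in isolated points by analyticity. We continue along this line beyond $p$. The nearby parallel lines carry no vertices near $p$. Those which hit $\Delta$ form a null set, and carry no trees before the point where they hit. Along the others, sliding the root gives a bijection of trees. So if the outgoing segment is tame, then so is the incoming one.

\emph{The case $\langle e,\gamma\rangle\neq0$.} Choose the sign of $e$ so that $\langle e,\gamma\rangle>0$. The arc then arrives from $H^-$. Let $\gamma_R$ and $\gamma_L$ be the transports of $\gamma$ to $H^+$ across $\zeta>0$ and $\zeta<0$. They satisfy
\[
\gamma_R=T\gamma_L,\qquad T\mu=\mu+\langle e,\mu\rangle e .
\]
Let $F$ be the finite set of charges on $H^+$ consisting of $\gamma_R$, $\gamma_L$, and the summands outside $\Z e$ of the above splittings of $\gamma$. Each $\mu\in F$ has $\spe_p\mu=s\bar\gamma$ with $0<s\leq1$. It defines a line leaving $p$ into $H^+$. There are no vertices of charge $\mu$ off the wall near $p$, so this line has a first segment. Suppose all these segments are tame, with constants $\alpha_\mu$. We must show that the incoming segment is tame.

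A nearby incoming line which hits $\Delta$ carries no tree, and such lines form a null set. Every other nearby line crosses the wall once. There it either continues, or splits into elements of $F$ and positive multiples of $\operatorname{sign}(\zeta)e$. This bounds the number of trees. Moreover, almost everywhere $A$ is given by (\ref{WCFsolved}), with the data $\alpha_\mu$ and (\ref{initial}).

Let $\Theta$ be the decreasing product formed from the $\alpha_\mu$, and put $K_{\pm e}=\exp\sum_{j\geq1}X_{\pm je}/j^2$. The ray of $e$ precedes the rays of $F$, and the ray of $-e$ follows them. So by (\ref{WCF}), the increasing product of the incoming values on the remaining rays is
\[
\Theta_R=K_e^{-1}\Theta K_e\quad\text{for }\zeta>0,\qquad \Theta_L=K_{-e}\Theta K_{-e}^{-1}\quad\text{for }\zeta<0 .
\]
Let $n=\langle e,\mu\rangle>0$. The two conjugations send $X_\mu$ to the finite sums $(1-X_e)^nX_\mu$ and $(1-X_{-e})^nX_\mu$ respectively. Now
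\[
(1-X_e)^nX_\mu=(1-X_{-e})^n(-X_e)^nX_\mu=(1-X_{-e})^nX_{T\mu} .
\]
Hence $\Theta_R=T(\Theta_L)$. As $T$ preserves the bracket and the order of the rays, the coefficient of $\gamma_R$ in the factorisation of $\Theta_R$ equals that of $\gamma_L$ in the factorisation of $\Theta_L$. So $A$ has the same value on both sides, and the incoming segment is tame.
\end{proof}

\begin{rmk}
The last computation is the familiar cancellation between the monodromy of a focus-focus singularity and its two initial walls. It is the identity behind mutation invariance in \cite[\S 1]{GHKK}.
\end{rmk}

\subsection{Proofs of the main theorems}

\begin{prop}\label{prop:wild}
The flow lines which contain a wild segment form a thin family.
\end{prop}

\begin{proof}
Start on a wild segment, and follow its flow line for as long as the segments are wild. This arc converges to a point of $B$. If the point lies in $B^0$, the limiting mass is positive by Prop. \ref{prop:charge}, and Lemma \ref{lem:regular} provides a junction of type (R) to another wild segment. If it is a non-exceptional point of $\Delta^1$, Lemma \ref{lem:node} provides a junction of type (N). Repeating this, we obtain a chain in $\mathcal R$ which is infinite, or converges to $\Delta\setminus\Delta^1$, or converges to an exceptional point. Now apply Prop. \ref{prop:chains}.
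\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The set of states near which the number of trees is unbounded is closed. If $(b,\gamma)$ belongs to it, then by Lemma \ref{lem:regular} some flow line passing over $b$ contains a wild segment. There are countably many charges over each point, so by Prop. \ref{prop:wild} this set has dimension at most $d-3$.

The circles which meet its projection to $B^0$ fill a set of dimension at most $d-2$. Over any other circle, each state is the root of finitely many trees. By Prop. \ref{prop:charge}, only finitely many states of mass at most $M$ over the circle are roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WCS}]
\emph{Local constancy.} The union of the wild segments is closed in $\W\setminus\mathcal V$ and has codimension at least two. Removing it disconnects no component. So on each component of $\W\setminus\mathcal V$, the function $A$ is almost everywhere equal to one constant, which we take as the value of $a$. This gives item 2 of Def. \ref{def:WCS}. A component on which $a\neq0$ is contained in $\mathcal R$, so the support is gapped. The initial values are given by (\ref{initial}).

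\emph{Wall-crossing formula.} Let $\Lambda\subset\Gamma$ be a saturated rank two lattice with $\langle\cdot,\cdot\rangle\neq0$. The locus $\{y|_\Lambda=0\}$ is a transversal for the flow of each charge in $\Lambda$. Since $A$ is constant along segments, for almost every point of this locus we have $A=a$ on all the adjacent segments. Sorting the trees by their splitting at that point gives (\ref{WCFsolved}). By item 2, the formula then holds wherever $\ker y_b=\Lambda$.

\emph{Support property.} Work in a small ball $U\subset B^0$, and choose a complement to $\Gamma_0$, so that $\gamma=\gamma'+\gamma_0$ with $\gamma_0\in\Gamma_0$. By Prop. \ref{prop:charge}, all states of $\mathcal R$ over $U$ satisfy $|\gamma'|\leq CZ(\gamma)$. In particular their mass is at least some $c>0$. It remains to bound $\gamma_0$.

Suppose $a(b,\gamma)\neq0$, with $b$ in a smaller ball and $\ker y_b$ of rank one. Since $(y,\re Z|_{\Gamma_0})$ is a submersion, there is a path in $U$ from $b$ to some $b'$, along which $y$ is constant and $\re Z(\gamma_0)$ drops by $\epsilon|\gamma_0|$. Here $\epsilon>0$ is independent of the state. As long as $Z(\gamma)>0$, the path defines a state outside $\mathcal V$, so $a$ stays nonzero and $Z(\gamma)\geq c$. By continuity this holds along the whole path. Therefore
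\[
0<Z_{b'}(\gamma)\leq Z_b(\gamma)+C|\gamma'|-\epsilon|\gamma_0|,
\]
which gives $|\gamma_0|\leq CZ_b(\gamma)$.

\emph{Uniqueness.} Let $a'$ be a second such structure. The closure $\mathcal G$ of the union of the two supports is gapped. Call a flow line \emph{generic} if it satisfies two conditions. First, at each of its points $\ker y$ has rank one, or has rank two with $\langle\cdot,\cdot\rangle\neq0$. Second, it does not converge to a point $p\in\Delta^1$ with $\spe_p\gamma\neq0$.

The first condition holds for almost every line, since $y$ is a submersion. So does the second, since $y_p(\spe_p\gamma)=0$ is a proper analytic condition on $\Delta^1$ by Lemma \ref{lem:exceptional}. Splitting in rank two lattices acts on flow lines by countably many local diffeomorphisms. Hence for almost every line, all lines reached from it by finitely many such splittings are generic.

If $a\neq a'$, they differ on an open chamber. Start in this chamber, on a line with the last property which lies outside the thin family of Prop. \ref{prop:chains}. Follow the line while $a$ and $a'$ differ. If they cease to differ at a point of $B^0$, then some monomial in (\ref{WCFsolved}) takes different values for the two structures. This gives a junction of type (R) in $\mathcal G$ to another arc on which they differ. By our choice of line, the resulting chain is finite, and converges to $\Delta^1$ with a charge $ke$. But $a$ and $a'$ agree there, a contradiction.
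\end{proof}

\subsection{Open questions}

\begin{Question}
Do the theorems hold when $D=0$, or for non-admissible polar parts?
\end{Question}

The spectral curves can then be reducible or non-reduced. For reducible curves, a sum of vanishing cycles may be a nonzero element of $\Gamma_0$, and the first part of Prop. \ref{prop:charge} no longer follows from our proof. At the nilpotent cone of an $SL_N$ system there are no invariant periods, so the map $\Psi$ gives no information. The monotonicity formula and tangent cone analysis of \cite{Li} suggest that a chain converging to such a point is asymptotically radial. One could then try to use the periods which are invariant along the limiting ray.

\begin{Question}
Do the invariants of Theorem \ref{thm:WCS} agree with the counts of finite webs in spectral networks \cite{GMN}, and with the Donaldson--Thomas invariants of the associated Calabi--Yau threefold?
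\end{Question}

This agreement is predicted in \cite[\S 1.2]{KS}. By the uniqueness in Theorem \ref{thm:WCS}, it would suffice to show that those counts form a wall-crossing structure with gapped support, in which the vanishing cycle of a node has the standard values.

\end{document}
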